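\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Criterion}[Theorem]{Criterion}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Setup}[Theorem]{Setup}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Disconnected mutation graphs]{Disconnected mutation graphs of oriented matroids by monomial splittings}
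\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{52C40, 05B35, 13F55, 13D02}
\keywords{Oriented matroids, Mutations, Cordovil--Las Vergnas conjecture, Splittings of monomial ideals, Linear syzygies}

\begin{abstract}
A mutation of a uniform oriented matroid reverses the sign of a single basis. Cordovil and Las Vergnas conjectured that any two uniform oriented matroids of the same rank and size are connected by mutations. We view mutations as the linear syzygies of a monomial ideal whose generators choose one variable from each of a family of matched pairs, and we split this ideal into two parts with no linear syzygy between them. This disproves the conjecture in rank four, the smallest rank possible. As a consequence, for all large $n$, the mutation graph in rank $r$ on $n$ elements is connected if and only if $\min\{r,n-r\}\le3$.
\end{abstract}

\maketitle

\section*{Introduction}

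A classical theorem of Ringel \cite{Ri} says that any simple arrangement of pseudolines can be turned into any other of the same size by flipping one triangle at a time. In higher dimension, simple arrangements are encoded by \textit{uniform oriented matroids}. Such an object, of rank $r$ on $n$ elements, assigns a sign to each $r$--subset, and the analogue of a triangle flip is a \textit{mutation}, that is, the reversal of exactly one sign. Cordovil and Las Vergnas conjectured that any two uniform oriented matroids of rank $r$ on $n$ elements are connected by a sequence of mutations. The conjecture was recorded in 1988 by Roudneff and Sturmfels \cite{RS}; see also \cite[Section 7.3]{BLSWZ}.

The conjecture holds in rank and corank at most three by Ringel's theorem, and it holds for pairs of realizable oriented matroids \cite{RS}. Knauer and Marc verified it for $n\le9$ \cite{KM}. In the opposite direction, there are uniform oriented matroids of rank four in which some element takes part in no mutation \cite{RG,BR}. Mn\"ev and Richter-Gebert found disconnected extension spaces \cite{MRG}, and Liu found a vector configuration whose zonotopal tilings are not connected by flips \cite{Liu}. In the last two results an underlying oriented matroid is held fixed, whereas the conjecture allows every sign to change. To the best of our knowledge, it has remained open in each rank $r\ge4$.

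Crupi and Ficarra \cite{CF} study cover ideals of very well--covered graphs through the Betti splittings of \cite{FHV}. Each generator of such an ideal chooses one variable from every edge $x_iy_i$ of a perfect matching. They split the ideal at one matched pair, and they compute the intersection of the two parts from the neighbors of that pair. This tells which generators admit the exchange $x_i\leftrightarrow y_i$, and these exchanges are the linear syzygies. Uniform oriented matroids give an ideal of the same shape, with one matched pair for each $r$--subset, and its exchanges are the mutations. The theorems of \cite{CF} do not apply to this ideal. We find a set of pairs in which every exchange is prevented by neighbors from the same set.

In this article we prove that the Cordovil--Las Vergnas conjecture is false. There is a uniform oriented matroid of rank four that no sequence of mutations makes realizable.

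The article is organized as follows. Section \ref{sec:1} fixes the notation for ideals of matched pairs and for chirotopes. In Section \ref{sec:2} we split the chirotope ideal and introduce \textit{locked sets} of bases. A nonempty locked set disconnects the mutation graph (Proposition \ref{prop:locked}).

In Section \ref{sec:3} we attach a uniform chirotope of rank four to a graph whose vertices carry vectors and whose triangles carry linear forms (Theorem \ref{thm:chirotope}). We then give a condition on the graph that produces a locked set (Criterion \ref{crit:closed}). The closest earlier construction is Liu's \cite{Liu}, which also perturbs vectors of the form $e_i-e_j$ and obstructs flips inside copies of $K_4$. Obstructions that protect one another also underlie Santos's disconnected space of triangulations \cite{Sa}. The additional task here is to lock the bases that were independent before the perturbation. We do this with a parity condition on three matched pairs of edges.

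Each lock relies on further bases, which must be locked in turn. The estimates in Section \ref{sec:4} show that this process stays in a compact family of configurations. In Section \ref{sec:5} we make it finite, with the help of a covering construction of Hodkinson and Otto \cite{HO}, and obtain our main result (Theorem \ref{thm:main}). We deduce that, for all large $n$, the mutation graph is connected exactly when $\min\{r,n-r\}\le3$ (Theorem \ref{thm:class}). In rank four the number of components tends to infinity with $n$, even up to isomorphism (Corollary \ref{cor:many}).

No computer calculation is used. The example comes from a compactness argument, and we do not estimate its size.

\section{Preliminaries}\label{sec:1}

This section gathers the definitions and the known facts used later.

\subsection{A glimpse at ideals of matched pairs.}
Let $\cB$ be a set with $D$ elements, let $K$ be a field, and let $S=K[x_B,y_B:B\in\cB]$. To $\sigma\in\{\pm1\}^{\cB}$ we attach the monomial
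$$
u_\sigma=\prod_{\sigma(B)=1}x_B\prod_{\sigma(B)=-1}y_B.
$$
Let $J$ be generated by monomials of this form, and let $\cG(J)$ be its minimal monomial generating set. The \textit{exchange graph} of $J$ has vertex set $\cG(J)$. Two generators are adjacent if they differ at exactly one pair, that is, if their least common multiple has degree $D+1$.

Let $I_1,I_2$ be nonzero monomial ideals with $\cG(J)=\cG(I_1)\sqcup\cG(I_2)$. We call the splitting $J=I_1+I_2$ \textit{separated} if no edge of the exchange graph joins $\cG(I_1)$ to $\cG(I_2)$. Equivalently, $I_1\cap I_2$ is generated in degrees at least $D+2$. In that case the exact sequence $0\to I_1\cap I_2\to I_1\oplus I_2\to J\to0$ gives
$$
\Tor_i^S(K,J)_{D+i}\cong\Tor_i^S(K,I_1)_{D+i}\oplus\Tor_i^S(K,I_2)_{D+i}\qquad\text{for all }i.
$$
A separated splitting exists if and only if the exchange graph is disconnected.

\begin{Example}\label{ex:CF}
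Let $J$ be the cover ideal of a Cohen--Macaulay very well--covered graph with $2D$ vertices. By \cite[Proposition 2.3 and Lemma 3.3]{CF}, splitting $J$ at the last matched pair gives monomial multiples of two smaller ideals of the same kind, whose intersection is generated in degree $D+1$. By induction, the exchange graph is connected.

The graph in \cite[Example 1.13]{CF} that is not Cohen--Macaulay has cover ideal
$$
(x_1x_2x_3x_4,\ x_1y_2x_3x_4,\ y_1x_2x_3x_4)+(x_1x_2y_3y_4).
$$
This splitting is separated. Because of the edges $x_3y_4$ and $x_4y_3$, each of the last two pairs prevents the exchange at the other one. We shall reproduce this behavior for oriented matroids.
\end{Example}

\subsection{A glimpse at chirotopes and mutations.}
Let $E$ be a set with $n$ elements. A \textit{uniform chirotope} of rank $r$ on $E$ is an alternating map $\chi$ from the $r$--tuples of distinct elements of $E$ to $\{\pm1\}$ with the following property. For every $(r-2)$--tuple $z$ and all further distinct elements $a,b,c,d$, the three signs
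\begin{equation}\label{eq:GP}
\chi(z,a,b)\chi(z,c,d),\qquad-\chi(z,a,c)\chi(z,b,d),\qquad\chi(z,a,d)\chi(z,b,c)
\end{equation}
are not all equal. By \cite[Theorems 3.5.5 and 3.6.2]{BLSWZ}, the pairs $\{\chi,-\chi\}$ are exactly the uniform oriented matroids. The $r$--subsets of $E$ are called \textit{bases}. The signs of the determinants of $n$ vectors in general position in $\RR^r$ form a uniform chirotope, and such a chirotope is called \textit{realizable}.

The \textit{mutation graph} $\Gamma(n,r)$ has the uniform chirotopes of rank $r$ on $\{1,\dots,n\}$ as vertices. Two of them are adjacent if they differ on exactly one basis. We use the following results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Every uniform chirotope of rank at most three is connected by mutations to a realizable one \cite{Ri}, \cite[Section 6.4]{BLSWZ}.
\item\label{F2} Duality, which replaces each basis by its complement, induces an isomorphism $\Gamma(n,r)\cong\Gamma(n,n-r)$ \cite[Section 3.5]{BLSWZ}.
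\item\label{F3} Every uniform chirotope $\chi$ extends to a uniform chirotope of the same rank with one more element \cite[Section 7.2]{BLSWZ}. Dually, there is a uniform chirotope $\chi'$ of rank $r+1$, with one more element $z$, such that $\chi'(z,\,\cdot\,)=\chi$.
\end{enumerate}

\begin{Lemma}\label{lem:real}
\textup{(\cite{RS}).} All realizable vertices of $\Gamma(n,r)$ lie in one component.
\end{Lemma}
\begin{proof}
Distinct maximal minors of a generic $r\times n$ matrix are coprime. Hence, after a small perturbation of two given realizations, the segment joining them contains no matrix at which two of these minors vanish. Along this segment the signs change one at a time.
\end{proof}

We call this component the \textit{principal component}. It is preserved by negation, by relabeling and by reorientation of elements. Therefore $\Gamma(n,r)$ is connected if and only if its quotient by any group of these operations is connected. In particular, the labeled and unlabeled forms of the Cordovil--Las Vergnas conjecture are equivalent.

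\section{Splittings of the chirotope ideal}\label{sec:2}

In this section we describe the exchanges in the ideal of all uniform chirotopes, and we isolate the structure that will give a separated splitting.

Let $\cB$ be the set of $r$--subsets of $E=\{1,\dots,n\}$. Evaluating a chirotope on increasing tuples makes it an element of $\{\pm1\}^{\cB}$. The \textit{chirotope ideal} is
$$
J_{n,r}=(u_\chi:\chi\text{ is a uniform chirotope of rank }r\text{ on }E).
$$
Its exchange graph is $\Gamma(n,r)$.

Fix $B\in\cB$, and split $J_{n,r}=x_BJ_1+y_BJ_2$ by sorting the generators according to the variable they take from the pair $x_B,y_B$. A chirotope $\chi$ admits a mutation at $B$ exactly when the monomial obtained from $u_\chi$ by deleting this variable lies in $J_1\cap J_2$. As in \cite[Lemma 3.3]{CF}, this is decided by the neighbors of the pair. Here the \textit{neighbors} of $B$ are the bases $(B\setminus b)\cup e$ with $b\in B$ and $e\notin B$.

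Order $B$ in any way, and let $M(e,b)$ be the value of $\chi$ on the tuple obtained by putting $e$ in the place of $b$. The next statement is a form of the standard criterion for mutations \cite{RS}.

\begin{Lemma}\label{lem:exchange}
The chirotope $\chi$ admits a mutation at $B$ if and only if, for all $a,b\in B$, the sign $M(e,a)M(e,b)$ does not depend on $e\notin B$.
\end{Lemma}
\begin{proof}
Condition \eqref{eq:GP} is symmetric in its last four elements. So the conditions that involve $B$ are those with $B=(z,a,b)$ and $c,d\notin B$. Their second and third signs are $M(c,b)M(d,a)$ and $-M(d,b)M(c,a)$. Such a condition holds for both values of $\chi(B)$ if and only if these two signs differ, that is, if and only if $M(c,a)M(c,b)=M(d,a)M(d,b)$.
\end{proof}

\begin{Definition}\label{def:lock}
A \textit{lock} of $B$ in $\chi$ consists of elements $b_1,\dots,b_q\in B$ and $e_1,\dots,e_q\notin B$ such that, with $b_{q+1}=b_1$,
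\begin{equation}\label{eq:lock}
\prod_{s=1}^qM(e_s,b_s)M(e_s,b_{s+1})=-1.
\end{equation}
The lock \textit{uses} the neighbors of $B$ that occur in this product. A set $\cL$ of bases is \textit{locked} in $\chi$ if every member of $\cL$ has a lock that uses only members of $\cL$.
\end{Definition}

The product in \eqref{eq:lock} does not change if we reorder $B$ or reorient elements.

\begin{Proposition}\label{prop:locked}
Let $\cL\ne\emptyset$ be locked in $\chi$. Let $I_1$ be generated by the monomials $u_{\chi'}\in\cG(J_{n,r})$ such that $\chi'$ agrees with $\chi$ on $\cL$, and let $I_2$ be generated by the remaining ones. Then $J_{n,r}=I_1+I_2$ is a separated splitting, and $\chi$ is not in the principal component.
\end{Proposition}
\begin{proof}
Both ideals are nonzero, since $u_\chi\in I_1$ and $u_{-\chi}\in I_2$. Let $\chi'$ agree with $\chi$ on $\cL$, and let $B\in\cL$. Then \eqref{eq:lock} also holds for $\chi'$. If $\chi'$ admitted a mutation at $B$, then Lemma \ref{lem:exchange} would allow us to replace each $e_s$ by $e_1$. The product would become $\prod_sM(e_1,b_s)^2=1$, a contradiction. So the splitting is separated.

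If the component of $\chi$ contained a realizable $\chi'$, then it would contain $-\chi'$ by Lemma \ref{lem:real}. But $\chi'$ and $-\chi'$ cannot both agree with $\chi$ on $\cL$.
\end{proof}

\section{The chirotope of a labeled graph}\label{sec:3}

In this section we construct uniform chirotopes of rank four on the edge set of a graph, and we give a criterion for them to have a nonempty locked set.

\begin{Setup}\label{setup}
A \textit{labeled graph} is a finite simple graph $G$ together with a nonzero vector $f_u\in\RR^5$ for each vertex $u$, and a linear form $h_\tau$ on $\RR^5$ for each triangle $\tau$. Triangles are unordered. We write $h_\tau(u)=h_\tau(f_u)$ and $[ijklm]=\det(f_i,f_j,f_k,f_l,f_m)$. We require the following.
\begin{enumerate}[label=(\roman*)]
\item The vectors at the vertices of a triangle $\tau$ are linearly independent, and $h_\tau$ vanishes on them.
\item Every $4$--clique $U$ is \textit{good}: the four numbers $h_{U\setminus u}(u)$, $u\in U$, are nonzero and do not all have the same sign.
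\end{enumerate}
\end{Setup}

A vertex $m$ is a \textit{cap} of the triangle $ijk$ if $\{i,j,k,m\}$ is a $4$--clique and
\begin{equation}\label{eq:cap}
\sgn h_{ijm}(k)=\sgn h_{jkm}(i)=\sgn h_{kim}(j)=-\sgn h_{ijk}(m)\ne0.
\end{equation}
A \textit{crossing} $(ij;k,l)$ is an ordered pair of distinct triangles $ijk$, $ijl$ with a common edge $ij$. Three distinct triangles $ijk$, $ijl$, $ijm$ form a \textit{positive triple} if
\begin{equation}\label{eq:positive}
h_{ijk}(l)h_{ijl}(k)\cdot h_{ijl}(m)h_{ijm}(l)\cdot h_{ijm}(k)h_{ijk}(m)>0.
\end{equation}

\begin{Definition}\label{def:closed}
Let $\cX$ be a set of crossings. A cap $m$ of $ijk$ is \textit{supported} if $(ij;m,k)$, $(jk;m,i)$ and $(ki;m,j)$ belong to $\cX$. A crossing $(ij;k,m)$ is \textit{held} if it belongs to $\cX$ or if $m$ is a supported cap of $ijk$. A positive triple is \textit{held} if the six crossings formed by its triangles are held.

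We say that $\cX$ is \textit{closed} if, for every $(ij;k,l)\in\cX$ and every $s\in\{\pm1\}$, there is a vertex $m$ such that $ijk$, $ijl$, $ijm$ is a held positive triple and
\begin{equation}\label{eq:side}
\sgn\big(h_{ijk}(m)\,[ijklm]\big)=s.
\end{equation}
\end{Definition}

We call a labeled graph \textit{generic} if the following three conditions hold. The first coordinate of every $f_u$ is $1$, so that $v_{uw}=f_w-f_u$ may be viewed in $\RR^4$. The vectors $v_e$ of any forest with at most four edges are linearly independent. Finally, $h_\tau(u)\ne h_\tau(w)$ for every triangle $\tau$ and every edge $uw$ not contained in $\tau$.

\begin{Lemma}\label{lem:generic}
If $\cX$ is closed in a labeled graph $G$, then the vectors and the forms can be changed so that $G$ is generic and $\cX$ is still closed.
\end{Lemma}
\begin{proof}
After a change of coordinates of positive determinant, the first coordinate $\varphi_u$ of each $f_u$ is nonzero. Replace $f_u$ by $f_u/\varphi_u$, and $h_\tau$ by $h_\tau/\prod_{u\in\tau}\varphi_u$. The four numbers attached to a $4$--clique are multiplied by a common factor, and the product in \eqref{eq:positive} is multiplied by a square. The product in \eqref{eq:side} is multiplied by a number with the sign of $\varphi_l$, which does not depend on $m$. So Setup \ref{setup} still holds and $\cX$ is still closed.

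Now move the points $f_u$ slightly, keeping the first coordinate equal to $1$. The edge vectors of a forest can be prescribed freely, so a general choice makes all forests with at most four edges independent. The plane of linear forms vanishing on a triangle varies continuously. In this plane choose a general form close to the old one. If $uw$ is not an edge of the triangle $ijk$, then $\{ij,jk,uw\}$ is a forest, so the general form does not vanish on $v_{uw}$. The finitely many strict inequalities that we need are preserved.
\end{proof}

For the rest of this section $G$ is generic and has at least four edges. We fix an orientation of each edge, but we evaluate $\chi$ on arbitrarily oriented edges, with the rule that reversing an edge changes the sign.

A \textit{displacement} assigns vectors $c_{uw}=-c_{wu}\in\RR^4$ to oriented edges. A set of four edges that is not a forest contains exactly one cycle. If $e_1,\dots,e_q$ is this cycle, coherently oriented, then adding columns gives
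\begin{equation}\label{eq:first}
\det(v_{e_1}+\varepsilon c_{e_1},\dots,v_{e_4}+\varepsilon c_{e_4})=\varepsilon\,\Delta_c(e_1,\dots,e_4)+O(\varepsilon^2).
\end{equation}
Here $\Delta_c$ is the determinant of $v_{e_1},\dots,v_{e_4}$ with $v_{e_q}$ replaced by $c_{e_1}+\dots+c_{e_q}$.

\begin{Lemma}\label{lem:local}
Let $U$ be a set of four vertices inducing a connected subgraph $G[U]$. There is a displacement $c=c^U$ on $G[U]$ such that $\Delta_c\ne0$ on every $4$--cycle of $G[U]$, and
$$
\sgn\Delta_c(ij,jk,ki,ul)=\sgn h_{ijk}(l)
$$
whenever $U=\{i,j,k,l\}$, $ijk$ is a triangle, and $ul$ is an edge with $u\in\{i,j,k\}$.
\end{Lemma}
\begin{proof}
Write $U=\{1,2,3,4\}$ and choose $\nu$ with $\det(v_{12},v_{13},v_{14},\nu)=1$. Put $c_{ij}=t_{ij}\nu$, with real numbers $t_{ij}=-t_{ji}$ for all six pairs, and let $t_{ijk}=t_{ij}+t_{jk}+t_{ki}$. The determinant $\det(v_{ij},v_{jk},t_{ijk}\nu,v_{ul})$ depends only on $l$, and we call it $a_l$. Explicitly,
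$$
(a_1,a_2,a_3,a_4)=(t_{234},\,-t_{134},\,t_{124},\,-t_{123}).
$$
As $t$ varies, this vector ranges over the hyperplane $a_1+a_2+a_3+a_4=0$. So every nonconstant pattern of nonzero signs occurs on a nonempty open set of $t$. If $U$ is a clique, then the required pattern is nonconstant by Setup \ref{setup}(ii). Otherwise at most two signs are prescribed. Finally, a general $t$ has nonzero sum along each $4$--cycle.
\end{proof}

\begin{Construction}\label{constr}
Fix the displacements $c^U$ of Lemma \ref{lem:local}. We define an alternating map $\chi=\chi_G$ on the $4$--tuples of distinct edges of $G$ as follows.
\begin{enumerate}
\item[-] On a forest, $\chi(e_1,\dots,e_4)=\sgn\det(v_{e_1},\dots,v_{e_4})$.
\item[-] On a triangle and a further edge,
\begin{equation}\label{eq:triangle}
\chi(ij,jk,ki,uw)=\sgn\big(h_{ijk}(w)-h_{ijk}(u)\big).
\end{equation}
\item[-] On a $4$--cycle with vertex set $U$, $\chi(ij,jk,kl,li)=\sgn\Delta_{c^U}(ij,jk,kl,li)$.
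\end{enumerate}
Formula \eqref{eq:triangle} is consistent. Indeed, rotating the triangle is an even permutation, while traversing it backwards reverses three edges and transposes two of them.
\end{Construction}

\begin{Theorem}\label{thm:chirotope}
The map $\chi_G$ is a uniform chirotope of rank four on $E(G)$.
\end{Theorem}
\begin{proof}
By construction $\chi$ never vanishes. Fix distinct edges $a,b$. We shall find a displacement $c$ with $c_a=c_b=0$ such that, for small $\varepsilon>0$,
\begin{equation}\label{eq:contraction}
\chi(a,b,e,e')=\sgn\det(v_a,v_b,v_e+\varepsilon c_e,v_{e'}+\varepsilon c_{e'})
\end{equation}
for all further distinct edges $e,e'$. The three--term Pl\"ucker identity then gives \eqref{eq:GP} for $z=(a,b)$.
\medskip\\
\textsc{Step 1.} Let $\{a,b,e\}$ be a forest, and let $\Phi(e)$ be the set of edges whose vectors lie in the span of $v_a,v_b,v_e$. We claim that there is a displacement $c^\Phi$ on $\Phi=\Phi(e)$ with $c^\Phi_a=c^\Phi_b=0$ and $\sgn\Delta_{c^\Phi}=\chi$ on all $4$--subsets of $\Phi$.

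If the forest is connected, with vertex set $U$, then $\Phi=E(G[U])$ and we start from $c^U$. Otherwise $\Phi$ has at most one further edge, which closes a triangle. Then there is at most one sign to match, and we can match it by \eqref{eq:first}. In both cases, choose a linear endomorphism $A$ of $\RR^4$ that sends $v_a,v_b$ to the displacements of $a,b$. Subtract $Av_g$ from the displacement of each $g\in\Phi$. This does not change the sums along cycles, and the claim follows.
\medskip\\
\textsc{Step 2.} Choose one $c^\Phi$ for each set $\Phi$ as above, and put $c_e=c_e^{\Phi(e)}$. At most one edge other than $a,b$ is left, namely the third edge of a triangle containing $a$ and $b$. If it exists, we may write $a=ij$ and $b=jk$. Choose $c_{ki}$ so that $\det(v_{ij},v_{jk},c_{ki},v)=h_{ijk}(v)$ for all $v\in\RR^4$. This is possible because $h_{ijk}$ vanishes on $v_{ij}$ and $v_{jk}$.

If $e$ or $e'$ is this third edge, then \eqref{eq:contraction} follows from \eqref{eq:first} and \eqref{eq:triangle}. If $\Phi(e)=\Phi(e')$, it follows from Step 1. In the remaining case $\{a,b,e,e'\}$ is a forest, and \eqref{eq:contraction} holds already for $\varepsilon=0$.
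\end{proof}

We can now pass from closed sets of crossings to locked sets of bases.

\begin{Criterion}\label{crit:closed}
If a generic labeled graph $G$ has a nonempty closed set $\cX$ of crossings, then $\chi_G$ has a nonempty locked set of bases.
\end{Criterion}
\begin{proof}
To a crossing $(ij;k,l)$ we attach the two bases $\{ij,ik,jk,ul\}$, $u\in\{i,j\}$. By \eqref{eq:triangle},
\begin{equation}\label{eq:crossing}
\chi(ij,ik,jk,ul)=\sgn h_{ijk}(l).
\end{equation}
To a positive triple $ijk$, $ijl$, $ijm$ we attach the eight bases that consist of $ij$ and one edge from each of the matched pairs $\{ik,jk\}$, $\{il,jl\}$, $\{im,jm\}$. Let $\cL$ be the set of bases attached to held crossings and to held positive triples. It is nonempty. We give a lock for each of its members.
\medskip\\
\textsc{Case 1.} Let $B=(ij,ik,jk,ul)$ be attached to a crossing $(ij;k,l)\in\cX$. Let $m_+$ and $m_-$ be the vertices given by Definition \ref{def:closed} for $s=1$ and $s=-1$. For $m\in\{m_+,m_-\}$ we have
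$$
M(im,ul)=\sgn h_{ijk}(m),\qquad M(im,jk)=\chi(ij,ik,im,ul)=-\sgn[ijklm].
$$
By \eqref{eq:side}, the product of these four signs is $-1$. So $jk,ul$ and $im_+,im_-$ form a lock. The bases that it uses are attached to the held crossings $(ij;k,m_\pm)$ and to the held positive triples $ijk$, $ijl$, $ijm_\pm$.
\medskip\\
\textsc{Case 2.} Let $B$ be attached to a crossing that is held through a supported cap $m$ of $ijk$. All three bases $\{ij,jk,ki,um\}$, $u\in\{i,j,k\}$, belong to $\cL$. By symmetry we may assume that $B=(ij,jk,ki,jm)$. By \eqref{eq:triangle},
\begin{align*}
M(im,jm)&=M(km,jm)=\sgn h_{ijk}(m),\\
M(im,ki)&=\chi(ij,jk,im,jm)=\chi(ij,jm,mi,jk)=\sgn h_{ijm}(k),\\
M(km,ki)&=\chi(ij,jk,km,jm)=\chi(jk,km,mj,ij)=-\sgn h_{jkm}(i).
\end{align*}
By \eqref{eq:cap}, the product of these four signs is $-1$. So $ki,jm$ and $im,km$ form a lock. It uses two of the three bases above, and two bases attached to $(ij;m,k)$ and $(jk;m,i)$. These crossings belong to $\cX$, because the cap is supported.
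\medskip\\
\textsc{Case 3.} Let $B=(ij,b_k,b_l,b_m)$ be attached to a held positive triple. For $w\in\{k,l,m\}$ write $\{iw,jw\}=\{b_w,e_w\}$, with both edges oriented towards $w$. By \eqref{eq:crossing},
\begin{align*}
M(e_k,b_l)M(e_k,b_m)&=\chi(ij,b_k,e_k,b_m)\,\chi(ij,b_k,b_l,e_k)\\
&=-\sgn\big(h_{ijk}(m)h_{ijk}(l)\big).
\end{align*}
The same formula holds after a cyclic permutation of $k,l,m$. By \eqref{eq:positive}, the product of the three expressions is $-1$. So $b_k,b_l,b_m$ and $e_m,e_k,e_l$ form a lock. It uses only bases attached to the six crossings of the triple, and these crossings are held.
\end{proof}

\section{Admissible pairs of flags}\label{sec:4}

Conditions \eqref{eq:positive} and \eqref{eq:side} concern triangles with a common edge, so they can be studied in a space of dimension three. In this section we show that they can be met repeatedly without the configurations degenerating.

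We work in an oriented Euclidean space of dimension three, and we fix the constants
$$
\kappa=1/30,\qquad\eta=10^{-5},\qquad\lambda=10^{-7},\qquad\delta=10^{-23}.
$$
For unit vectors, $|x\times y|$ is the sine of the angle between the lines they span, and it satisfies the triangle inequality. If $\xi,\zeta$ are nonparallel unit vectors and $o$ is a unit vector orthogonal to both, then
\begin{equation}\label{eq:sine}
|\zeta\cdot p|=|\xi\times\zeta|\,|p\times o|\qquad\text{for every unit vector }p\in\xi^\perp.
\end{equation}
Indeed, the projection of $\zeta$ to $\xi^\perp$ has length $|\xi\times\zeta|$ and is orthogonal to $o$.

A \textit{flag} is an ordered pair of orthogonal unit vectors. For flags $X=(x,\xi)$ and $Y=(y,\zeta)$ we put
$$
t(X,Y)=|\zeta\cdot x|,\q\qquad w(X,Y)=t(X,Y)/|\xi\times\zeta|,
$$
where $w$ is defined when $t>0$. By \eqref{eq:sine} we have $t\le|\xi\times\zeta|$ and $t\le w=|x\times o|$. If moreover $\xi\cdot y=0$, then $o=\pm y$ and $w=|x\times y|$.

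\begin{Definition}\label{def:adm}
The pair $(X,Y)$ is \textit{admissible} if $t\ge10\delta$, or if $t\ge\delta$ and $w\ge1/3$. It is \textit{strictly admissible} if the same holds with strict inequalities. We write $X\to Y$ if $(X,Y)$ is strictly admissible, $|x\times y|>\lambda$, and $(\xi\cdot y)(\zeta\cdot x)<0$.
\end{Definition}

Admissibility is a closed condition, while $X\to Y$ is an open one.

\begin{Lemma}\label{lem:bridge}
Let $X=(x,\xi)$ and $Y=(y,\zeta)$ be flags with $\rho=|\xi\cdot y|>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a flag $P=(p,\pi)$ with $\xi\cdot p=\pi\cdot y=0$ such that
$$
|x\times p|,\ |p\times y|\ge1/2,\qquad t(X,P),\ t(P,Y)\ge\rho/2.
$$
\item If $|\zeta\cdot x|\ge\kappa$ and $\rho\ge\kappa\delta$, then there is a flag $P=(p,\pi)$ with $\xi\cdot p=\pi\cdot y=0$ such that
$$
|x\times p|,\ |p\times y|>\lambda,\qquad t(X,P),\ t(P,Y)>10\delta.
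$$
\end{enumerate}
In both cases $\det(x,y,p)\ne0$.
\end{Lemma}
\begin{proof}
Note that $|\xi\times\zeta|\ge\rho$, and let $o$ be as in \eqref{eq:sine}. For a unit vector $p\in\xi^\perp$ we have $p\ne\pm y$, and we put $\pi=p\times y/|p\times y|$. Since $|\det(x,y,p)|=\rho\,|x\times p|$, we get
\begin{equation}\label{eq:bridge}
t(X,P)=\rho\,\frac{|x\times p|}{|p\times y|},\qquad t(P,Y)=|\xi\times\zeta|\,|p\times o|.
\end{equation}

(a). Given at most three lines through the origin of a plane, some line makes an angle of at least $30^\circ$ with each of them. Apply this in $\xi^\perp$ to $x$, to $o$, and to the projection of $y$ if it is nonzero. We obtain $p$ with $|p\times x|,|p\times o|,|p\times y|\ge1/2$. Now use \eqref{eq:bridge}.

(b). By \eqref{eq:sine} we have $|\xi\times\zeta|\ge\kappa$, $|x\times o|\ge\kappa$ and $|y\times o|\le\rho/\kappa$. Choose $p\in\xi^\perp$ with $|p\times o|=\eta$. Then
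$$
|p\times y|\ge t(P,Y)\ge\kappa\eta>\lambda>10\delta.
$$
The triangle inequality gives $|x\times p|\ge\kappa/2$ and $|p\times y|\le\eta+\rho/\kappa$. Since $\rho\ge\kappa\delta$,
$$
t(X,P)\ge\frac{\rho\kappa}{2(\eta+\rho/\kappa)}\ge\frac{\kappa^2\delta}{2(\eta+\delta)}\ge\frac{\kappa^2\delta}{4\eta}>10\delta,
$$
as required.
\end{proof}

\begin{Proposition}\label{prop:flags}
Let $(A,B)$ be an admissible pair, with $A=(a,\alpha)$ and $B=(b,\beta)$, and let $s\in\{\pm1\}$. There is a flag $C=(c,\gamma)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $B\to C$, $(\alpha\cdot c)(\gamma\cdot a)>0$, and $\sgn\big((\beta\cdot c)\det(b,a,c)\big)=s$.
\item For $(X,Y)\in\{(A,C),(C,A)\}$ and $s'\in\{\pm1\}$, there is a flag $P=(p,\pi)$ such that $X\to P\to Y$ and $\sgn\big((\xi\cdot p)\det(x,y,p)\big)=s'$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Put $t=t(A,B)$ and $o=\alpha\times\beta/|\alpha\times\beta|$. We first find a flag $C$ with
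\begin{equation}\label{eq:exact}
\beta\cdot c=0,\qquad(\alpha\cdot c)(\gamma\cdot a)>0,\qquad\sgn\big((\gamma\cdot b)\det(b,a,c)\big)=-s.
\end{equation}
For both choices of $(X,Y)$ we also find a flag $P$ as in Lemma \ref{lem:bridge}. Each of the pairs $(B,C)$, $(X,P)$, $(P,Y)$ will be strictly admissible, and the cross product of its first vectors will have length greater than $\lambda$.
\medskip\\
\textsc{Case 1.} Let $t\ge10\delta$. Choose a unit vector $c\in\beta^\perp$ with $|c\times b|,|c\times o|\ge1/2$. Then $|\alpha\cdot c|\ge t/2$ by \eqref{eq:sine}, and $|\det(b,a,c)|=t\,|b\times c|\ge t/2$.

Let $\gamma$ be the normalization of $\pm(b\times c)\pm(c\times a)$. It is orthogonal to $c$, and $|\gamma\cdot a|,|\gamma\cdot b|\ge t/4$. The two choices of sign determine the signs of $\gamma\cdot a$ and $\gamma\cdot b$ independently, so we can achieve \eqref{eq:exact}. Apply Lemma \ref{lem:bridge}(a) to $(A,C)$ and to $(C,A)$. For each of the new pairs, the value of $w$ is at least $1/2$, and the value of $t(\,\cdot\,,\cdot\,)$ is at least $t/8>\delta$.
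\medskip\\
\textsc{Case 2.} Let $t\ge\delta$ and $|a\times o|\ge1/3$. Put $\epsilon=s\cdot\sgn(\beta\cdot a)$. The unit vectors $\gamma$ with $\epsilon(\gamma\cdot o)(\gamma\cdot a)>0$ fill a fraction of at least $\arcsin(1/3)/\pi>1/10$ of the sphere. For a unit vector $z$, the band $|\gamma\cdot z|<\kappa$ fills the fraction $\kappa=1/30$. So we can choose such a $\gamma$ with
$$
|\gamma\cdot a|,\ |\gamma\cdot o|,\ |\gamma\cdot b|\ge\kappa.
$$
Then $\gamma\ne\pm\beta$. Let $c=\epsilon\,\beta\times\gamma/|\beta\times\gamma|$. We have
$$
\alpha\cdot c=\frac{\epsilon\,|\alpha\times\beta|\,(\gamma\cdot o)}{|\beta\times\gamma|},\qquad
\det(b,a,c)=-\frac{\epsilon\,(\gamma\cdot b)(\beta\cdot a)}{|\beta\times\gamma|}.
$$
This gives \eqref{eq:exact}, and also $|\alpha\cdot c|\ge\kappa t\ge\kappa\delta$. Moreover, $|b\times c|\ge t(B,C)\ge\kappa$. Apply Lemma \ref{lem:bridge}(a) to $(C,A)$, for which $\rho\ge\kappa$, and Lemma \ref{lem:bridge}(b) to $(A,C)$. For each of the new pairs, the value of $t(\,\cdot\,,\cdot\,)$ exceeds $10\delta$.
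\medskip

In both cases it remains to perturb. For each $(X,Y)$ and each $s'$, start from a separate copy of $P$. Move $p$ slightly out of $\xi^\perp$, to the side on which $(\xi\cdot p)\det(x,y,p)$ has sign $s'$. Take $\pi=\pm p\times y/|p\times y|$, with the sign for which $(\xi\cdot p)(\pi\cdot x)<0$. Then rotate $\pi$ slightly about $p$, so that $(\pi\cdot y)(\zeta\cdot p)<0$. Now (ii) holds.

Finally, rotate the flag $C$ by a still smaller amount, so that $(\beta\cdot c)(\gamma\cdot b)<0$. Property (ii) persists, and (i) follows from \eqref{eq:exact}.
\end{proof}

\section{A finite closed set of crossings and applications to mutation graphs}\label{sec:5}

In this section we build a labeled graph with a nonempty closed set of crossings, and we derive our results on mutations. We identify linear forms on $\RR^5$ with vectors through the scalar product.

A \textit{marked tetrahedron} $T=(ijl;k)$ consists of four linearly independent unit vectors $i,j,l,k\in\RR^5$ and, for each of its four triangles $\tau$, a unit vector $h_\tau$ orthogonal to $\tau$, called its \textit{label}. The triangle $ijl$ is the \textit{base}, and the other three are the \textit{sides}. We say that $T$ is \textit{capped} if $k$ is a cap of $ijl$ in the sense of \eqref{eq:cap}.

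For an edge $ij$ and a vector $u\notin\langle i,j\rangle$, let $\bar u$ be the normalized projection of $u$ to the three--dimensional space $\langle i,j\rangle^\perp$. Each edge $ij$ of the base gives a pair of flags
$$
\big((\bar l,h_{ijl}),\ (\bar k,h_{ijk})\big)
$$
in that space. These are the three \textit{pairs of $T$}. We call $T$ \textit{admissible} if
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} its three pairs are admissible, and
\item\label{T2} $\vol(Z)\ge\lambda^{|Z|-1}$ for every nonempty set $Z$ of its vertices.
\end{enumerate}
Here $\vol(Z)$ is the volume of the parallelepiped spanned by $Z$. The admissible marked tetrahedra form a compact set.

\begin{Definition}\label{def:completion}
Let $T=(ijl;k)$ be admissible, let $ij$ be an edge of its base, and let $s\in\{\pm1\}$. A \textit{completion} of $(T,ij,s)$ consists of
\begin{enumerate}
\item[-] a marked tetrahedron $(ijk;m)$, and
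\item[-] for each $(x,y)\in\{(l,m),(m,l)\}$ and each $s'\in\{\pm1\}$, a unit vector $p$ and marked tetrahedra $(ijx;p)$ and $(ijp;y)$ with the same label on $ijp$.
\end{enumerate}
The triangles $ijk$ and $ijl$ keep their labels from $T$, and $ijm$ has the same label throughout. We require the following.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The nine new tetrahedra are capped, and their pairs are strictly admissible.
\item\label{C2} The distances $\dist(m,\langle i,j,k\rangle)$, $\dist(p,\langle i,j,l\rangle)$ and $\dist(p,\langle i,j,m\rangle)$ exceed $\lambda$.
\item\label{C3} We have $h_{ijl}(m)h_{ijm}(l)>0$, and
$$
\sgn\big(h_{ijk}(m)[ijklm]\big)=s,\qquad\sgn\big(h_{ijx}(p)[ijxyp]\big)=s'.
$$
\end{enumerate}
\end{Definition}

Conditions \ref{C1}--\ref{C3} are open. They imply that the new tetrahedra are admissible. Indeed, each one arises from a triangle satisfying \ref{T2} by adding a vector at distance greater than $\lambda$ from its span.

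\begin{Lemma}\label{lem:completion}
Every $(T,ij,s)$ with $T$ admissible has a completion.
\end{Lemma}
\begin{proof}
Orient $\langle i,j\rangle^\perp$ so that $[ijxyp]$ and $\det(\bar x,\bar y,\bar p)$ have the same sign. Apply Proposition \ref{prop:flags} to $A=(\bar l,h_{ijl})$ and $B=(\bar k,h_{ijk})$. Put $(m,h_{ijm})=C$ and $(p,h_{ijp})=P$. Then \ref{C2} and \ref{C3} hold, and the new tetrahedra satisfy \ref{T2}. In each new tetrahedron, the pair at $ij$ is strictly admissible, and the labels of the base and of the side through $ij$ have opposite signs at the respective opposite vertices.

It remains to label the two other sides of each new tetrahedron. For such a side, take the unit vector that is orthogonal to it and lies in the span of the tetrahedron, with the sign required by \eqref{eq:cap}. Its absolute value at the opposite vertex is the distance of that vertex from the span of the side, which is at least $\lambda^3$ by \ref{T2}. So the corresponding pair has $t\ge\lambda^3>10\delta$. This proves \ref{C1}.
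\end{proof}

A \textit{net} consists of a finite set $\cN$ of unit vectors in $\RR^5$, any five of them independent, and a finite set $H(\tau)$ of unit vectors orthogonal to $\tau$ for each $3$--subset $\tau\subset\cN$. We require that $|\cN|\ge5$ and that no member of $H(\tau)$ vanishes at a point of $\cN\setminus\tau$. We also require that, on any two points of $\cN\setminus\tau$, the members of $H(\tau)$ take all four pairs of signs. A marked tetrahedron is \textit{in the net} if its vertices lie in $\cN$ and its labels lie in the sets $H(\tau)$.

\begin{Proposition}\label{prop:net}
There is a net with the following properties. It contains an admissible capped tetrahedron. For every admissible $T$ in the net, every $(T,ij,s)$ has a completion in the net.
\end{Proposition}
\begin{proof}
For each integer $\nu\ge1$, choose a net in which $\cN$ is $1/\nu$--dense in the unit sphere and each $H(\tau)$ is $1/\nu$--dense in the unit circle of $\tau^\perp$. Consider a finite configuration of unit vectors with labels on some independent triples. It can be approximated in these nets: first approximate the vectors, and then the labels. This is possible because the circle orthogonal to an independent triple varies continuously.

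Take four orthonormal vectors. Label three of their triangles by the opposite vector, and label the fourth, the base, by the negative of the opposite vector. Every close approximation of this tetrahedron is admissible and capped. So the first property holds for all large $\nu$.

Suppose that the second property fails for infinitely many $\nu$, say at $T_\nu$. By compactness, we may pass to a subsequence along which $T_\nu$ converges to an admissible $T$, while the chosen edge and the sign stay the same. Take a completion for $T$ by Lemma \ref{lem:completion}. Approximate its new vectors and its new labels in the $\nu$th net, keeping the vertices and labels of $T_\nu$ for the old ones. Since \ref{C1}--\ref{C3} are open, this is a completion for $T_\nu$ when $\nu$ is large, a contradiction.
\end{proof}

Fix such a net. Different completions may need different labels on the same triple of $\cN$. We therefore use many copies of each point, and then remove the $4$--cliques that are not good. The second stage below is a special case of the method of \cite{HO}.

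\begin{Construction}\label{constr:cover}
Give each set $H(\tau)$ the structure of a cyclic group, in any way. Let $V_0$ be the set of pairs $(p,\phi)$, where $p\in\cN$ and $\phi$ assigns an element of $H(\tau)$ to each $3$--subset $\tau$ containing $p$. We call $p$ the \textit{position} of the pair. If three elements of $V_0$ have distinct positions, forming the set $\tau$, then their label is the group sum of their three values $\phi(\tau)$. A set of four elements with distinct positions is \textit{bad} if it is not good in the sense of Setup \ref{setup}(ii).

The vertices of the graph $G$ are the pairs $(v,\psi)$, where $v\in V_0$ and $\psi$ assigns a color from $\{1,2,3\}$ to each bad set containing $v$. The position $f_u$ of a vertex $u$, and the label of any three vertices with distinct positions, are inherited from $V_0$. Two vertices $(v,\psi)$ and $(v',\psi')$ are adjacent if their positions differ and $\psi(U)\ne\psi'(U)$ for every bad set $U$ containing both $v$ and $v'$.
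\end{Construction}

\begin{Lemma}\label{lem:cover}
The graph $G$ is a labeled graph, and it has the following extension property. Let $Z$ be a set of vertices with distinct positions, and let $p\in\cN$ differ from these positions. For all distinct $u,u'\in Z$, prescribe a label in $H(\{f_u,f_{u'},p\})$. Suppose that, with these labels, $p$ forms a good set with any three elements of $Z$. Then some vertex of position $p$ is adjacent to all of $Z$ and has the prescribed labels.
\end{Lemma}
\begin{proof}
A $4$--clique lying over a bad set $U$ would assign four different colors to $U$, which is impossible. So $G$ satisfies Setup \ref{setup}.

Different pairs $\{u,u'\}\subseteq Z$ give different triples $\{f_u,f_{u'},p\}$. Hence we can choose $\phi$ so that $v=(p,\phi)$ has all the prescribed labels. By assumption, a bad set $U$ containing $v$ contains the images in $V_0$ of at most two elements of $Z$. Let $\psi(U)$ differ from the colors that these elements give to $U$. Then $(v,\psi)$ is the required vertex.
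\end{proof}

We are ready for the main result.

\begin{Theorem}\label{thm:main}
There is a uniform chirotope of rank four with a nonempty locked set of bases. It is not connected by mutations to any realizable chirotope. In particular, the Cordovil--Las Vergnas conjecture is false.
\end{Theorem}
\begin{proof}
By Lemma \ref{lem:generic}, Theorem \ref{thm:chirotope}, Criterion \ref{crit:closed} and Proposition \ref{prop:locked}, it is enough to find a nonempty closed set of crossings in the graph $G$ of Construction \ref{constr:cover}.

Call a cap $k$ of a triangle $ijl$ of $G$ \textit{admissible} if the positions and the labels form an admissible tetrahedron $(ijl;k)$. Let $\cX_1$ be the set of crossings $(ij;k,l)$ such that $k$ is an admissible cap of $ijl$. By Lemma \ref{lem:cover}, we can lift the admissible capped tetrahedron of Proposition \ref{prop:net} to $G$ one vertex at a time. So $\cX_1\ne\emptyset$. With respect to any set of crossings containing $\cX_1$, every admissible cap is supported. Therefore
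\begin{equation}\label{eq:held}
\begin{gathered}
\text{if $k$ is an admissible cap of $ijl$, then $(ij;k,l)$ and $(ij;l,k)$ are held,}\\
\text{and }h_{ijk}(l)h_{ijl}(k)<0.
\end{gathered}
\end{equation}
\textsc{Step 1.} For each $(ij;k,l)\in\cX_1$ and each $s\in\{\pm1\}$, choose a completion in the net. We lift it to $G$, and we use the same letters for the new vertices and for their positions. By \ref{C3}, the positions of $i,j,k,l,m$ are distinct, and so are those of $i,j,l,m,p$.

Apply Lemma \ref{lem:cover} with $Z=\{i,j,k\}$. This is allowed because a capped tetrahedron is good. We obtain a vertex $m$ that is an admissible cap of $ijk$.

For each of the four vectors $p$, take $Z=\{i,j,l,m\}$. The completion prescribes the labels of all triples $uu'p$ with $u,u'\in Z$, except for $lmp$. It makes $\{i,j,l,p\}$ and $\{i,j,m,p\}$ good. By the definition of a net, we can choose the missing label so that
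$$
h_{lmp}(i)\,h_{ilm}(p)<0,\qquad h_{lmp}(j)\,h_{jlm}(p)<0.
$$
Then $\{i,l,m,p\}$ and $\{j,l,m,p\}$ are good as well. Lemma \ref{lem:cover} gives a vertex $p$ such that $p$ is an admissible cap of $ijx$, and $y$ is an admissible cap of $ijp$.

Let $\cX_2$ consist of the crossings $(ij;l,m)$ and $(ij;m,l)$ that arise from all these lifts, and let $\cX=\cX_1\cup\cX_2$.
\medskip\\
\textsc{Step 2.} We check that $\cX$ is closed. Let $(ij;k,l)\in\cX_1$ and $s\in\{\pm1\}$, and let $m$ be the vertex found in Step 1. By \eqref{eq:held}, the pairs $k,l$ and $k,m$ each contribute a negative factor to \eqref{eq:positive}, and their crossings are held. By \ref{C3}, the pair $l,m$ contributes a positive factor, and its crossings lie in $\cX_2$. So $ijk$, $ijl$, $ijm$ is a held positive triple, and \eqref{eq:side} holds by \ref{C3}.

Now let $(ij;x,y)\in\cX_2$ and $s'\in\{\pm1\}$, and let $p$ be the corresponding vertex from Step 1. By \eqref{eq:held}, the pairs $x,p$ and $p,y$ contribute negative factors, and their crossings are held. The pair $x,y$ contributes a positive factor, and its crossings lie in $\cX_2$. So $ijx$, $ijy$, $ijp$ is a held positive triple, and the required sign is again given by \ref{C3}.
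\end{proof}

Together with Ringel's theorem, this settles the question for all but finitely many pairs $(n,r)$.

\begin{Theorem}\label{thm:class}
There is an integer $n_0$ such that, for all $n\ge n_0$ and $1\le r<n$, the following conditions are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Any two uniform oriented matroids of rank $r$ on $n$ elements are connected by mutations.
\item The same holds up to relabeling and reorientation.
\item The ideal $J_{n,r}$ has no separated splitting.
\item $\min\{r,n-r\}\le3$.
\end{enumerate}
\end{Theorem}
\begin{proof}
By Section \ref{sec:1}, each of (i)--(iii) says that $\Gamma(n,r)$ is connected. This follows from (iv) by \ref{F1}, \ref{F2} and Lemma \ref{lem:real}.

Let $\chi$ be the chirotope of Theorem \ref{thm:main}. Let $\cL$ be its locked set, let $n_1$ be its number of elements, and put $n_0=2n_1$. Suppose that (iv) fails. By \ref{F2} we may assume that $4\le r\le n/2$, so that $n-r\ge n_1$. By \ref{F3} there is a uniform chirotope $\chi'$ of rank $r$ on $n$ elements, with an $(r-4)$--tuple $z$ of new elements, such that $\chi'(z,\,\cdot\,)$ restricts to $\chi$. The bases $z\cup B$, $B\in\cL$, form a locked set in $\chi'$. By Proposition \ref{prop:locked}, $\Gamma(n,r)$ is disconnected.
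\end{proof}

\begin{Corollary}\label{cor:many}
Let $n_1$ be as in the preceding proof. The mutation graph on the isomorphism classes of uniform oriented matroids of rank four on $n\ge4$ elements has more than $n/n_1$ components.
\end{Corollary}
\begin{proof}
For a uniform chirotope of rank four, let $\mu$ be the least number of elements that must be deleted to obtain a chirotope in a principal component. Deleting elements turns a mutation into a mutation or into the identity, and it preserves realizability. Hence $\mu$ is constant on components, and deleting one element lowers $\mu$ by $0$ or $1$. Clearly $\mu$ is invariant under isomorphism.

Put $q=\lfloor n/n_1\rfloor$. We may assume that $q\ge1$. Apply Lemma \ref{lem:generic} and Construction \ref{constr} to the disjoint union of $q$ copies of $G$ and $n$ isolated edges. The restriction of the resulting chirotope to the isolated edges is realizable, so it has $\mu=0$. Each copy of $G$ carries a nonempty locked set. So the restriction to a set of $n$ edges containing all $q$ copies has $\mu\ge q$.

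Pass from the first set of $n$ edges to the second by replacing one edge at a time. At each step $\mu$ changes by at most one. Hence it takes all the values $0,1,\dots,q$.
\end{proof}

A locked set prevents only the mutations at its own members. Thus our construction does not decide whether every uniform oriented matroid admits at least one mutation. We also expect that Corollary \ref{cor:many} is far from sharp.

\medskip
\noindent\textbf{Conjecture.} For fixed $r\ge4$, the graph $\Gamma(n,r)$ has $2^{\Theta(n^{r-1})}$ components.

\end{document}
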